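\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[top=1in, bottom=1in, left=1in, right=1in]{geometry}
\allowdisplaybreaks[1]

\newcommand{\norm}[1]{\left\lVert#1\right\rVert}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\expec}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\dist}{dist}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}

\begin{document}

\title{Extension of the return times theorem to $L(\log L)^\alpha$ and its failure in $L^1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that H\"older duality cannot be broken at $L^1$ in Bourgain's return times theorem. Every aperiodic system carries an integrable function $f$ such that, for almost every $x$, the averages
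\[ \frac1N\sum_{n=1}^N f(T^nx)\,g(S^ny) \]
diverge almost everywhere for some $g$ lying in every $L^q$, $q<\infty$. The transition takes place at a power of the logarithm. For $g\in L^q$, the theorem fails for $f\in L(\log L)^\alpha$ when $\alpha<1/(2q)$, and for $q\ge2$ it holds when $\alpha>4/q$. We apply these results to double recurrence weights and to polynomial Wiener-Wintner averages.
\end{abstract}

\maketitle

\section*{Notations/Conventions}
\begin{itemize}
\item A \emph{system} is a standard probability space with an invertible measure-preserving transformation. It is \emph{aperiodic} if its periodic points form a null set.
\item A sequence $(w_n)$ is \emph{good for $L^q$} if, for every system $(Y,\mathcal G,\nu,S)$ and every $g\in L^q(\nu)$, the averages $\frac1N\sum_{n=1}^N w_n\,g(S^ny)$ converge for $\nu$-a.e. $y$.
\item Logarithms are to base $2$, and $f\in L(\log L)^\alpha$ means $\int|f|\log^\alpha(2+|f|)\,d\mu<\infty$. Always $\alpha\ge0$.
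\item We write $\TT=\RR/\ZZ$ and $e(t)=e^{2\pi it}$. The distance from $t$ to $\ZZ$ is $\|t\|$, and $\expec_{k\in I}$ is the average over a finite set $I$.
\item For a bounded function $m$ on $\TT$, the operator $m(D)$ on $\ell^2(\ZZ)$ multiplies $\hat g(\theta)=\sum_y g(y)e(-y\theta)$ by $m(\theta)$.
\item A sequence $(z_j)$ has $n$ \emph{jumps of size $\eta$} if there are $j_1<j_1'\le j_2<j_2'\le\dots\le j_n<j_n'$ with $|z_{j_i}-z_{j_i'}|>\eta$ for each $i$.
\item $A\lesssim B$ means $A\le CB$ with $C$ absolute. Other dependencies are shown by subscripts.
\end{itemize}

\section{Introduction}
Assani and Moore \cite{AM} obtained the following Wiener-Wintner theorem for double recurrence.

\begin{theorem}\label{WW}
Let $(X,\mathcal F,\mu,T)$ be ergodic, let $a\neq b$ be integers, and let $f_1,f_2\in L^\infty(\mu)$. For $x$ outside a single null set, the averages
\begin{equation}\label{wwavg}
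\frac1N\sum_{n=1}^N f_1(T^{an}x)f_2(T^{bn}x)\phi(p(n))
\end{equation}
converge for every real polynomial $p$ and every continuous $\phi:\TT\to\CC$.
\end{theorem}

They deduce that the weights $f_1(T^{an}x)f_2(T^{bn}x)$ give $L^2$-convergence in every second system. The almost everywhere form of such a statement is a return times theorem. It is due to Zorin-Kranich \cite{ZK} for these weights, and to Bourgain \cite{Bourgain} for a single function (see also \cite{Rudolph}).

\begin{theorem}[Bourgain]\label{RT}
Let $(X,\mathcal F,\mu,T)$ be a system, let $1/p+1/q\le1$, and let $f\in L^p(\mu)$. Then $(f(T^nx))_n$ is good for $L^q$ for $\mu$-a.e. $x$.
\end{theorem}

Birkhoff's theorem extends Theorem \ref{WW}, and the norm convergence, to $f_1\in L^1$. Assani asked how far the restriction $1/p+1/q\le1$ in Theorem \ref{RT} can be relaxed; see \cite{Assani,AP}. Demeter, Lacey, Tao and Thiele \cite{DLTT} proved the theorem for all $p>1$ and $q\ge2$, and the range was later enlarged to $p,q>1$ with $1/p+1/q<3/2$ \cite{Demeter,OSTTW}. In the other direction, Assani, Buczolich and Mauldin \cite{ABM} showed that it fails for $p=q=1$. As far as we know, the pairs $(1,q)$ with $1<q<\infty$ had not been decided.

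In this paper we decide all of these pairs, and we locate the transition between failure and validity up to a factor of $8$ in the exponent of the logarithm when $q\ge 2$.

\begin{theorem}\label{Main}
Let $(X,\mathcal F,\mu,T)$ be a system.
\begin{enumerate}
\item Suppose that $T$ is aperiodic, and let $\Psi:[0,\infty)\to[0,\infty)$ be nondecreasing with $\Psi(0)=0$. There is a nonnegative $f\in L^1(\mu)$ such that, for $\mu$-a.e. $x$, every aperiodic system $(Y,\mathcal G,\nu,S)$ carries a function $g\ge0$ with $\int\Psi(g)\,d\nu<\infty$ and
\begin{equation}\label{div}
\limsup_{N\to\infty}\frac1N\sum_{n=1}^N f(T^nx)g(S^ny)=\infty\qquad\text{for $\nu$-a.e. }y.
\end{equation}
\item Suppose that $T$ is aperiodic and $1\le q<\infty$. There is a nonnegative $f$, belonging to $L(\log L)^\alpha$ for every $\alpha<1/(2q)$, such that for $\mu$-a.e. $x$ every aperiodic system carries a nonnegative $g\in L^q(\nu)$ satisfying \eqref{div}.
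\item If $2\le q<\infty$, $\alpha>4/q$ and $f\in L(\log L)^\alpha$, then $(f(T^nx))_n$ is good for $L^q$ for $\mu$-a.e. $x$.
\end{enumerate}
\end{theorem}

Taking $\Psi(t)=e^t-1$ in (1) shows that the return times theorem fails for $(L^1,L^q)$ for every finite $q$. Indeed $L^\infty$ is the only Orlicz space that can be paired with $L^1$. The example of \cite{ABM} rests on the last term $f(T^Nx)g(S^Ny)/N$ of the average. That term cannot cause divergence when $q>1$, because $\sum_n|f(T^nx)/n|^q<\infty$ a.e. for $f\in L^1$. Our example uses a different mechanism, and it also strengthens the known failure for $q=1$ to $L(\log L)^\alpha$ with $\alpha<1/2$.

Part (3) contains the convergence theorem for averages in \cite{DLTT}, since $L^p\subset L(\log L)^\alpha$ for $p>1$. Its proof is short and uses no Carleson-type theorem.

\subsection{Remarks}
The idea behind (1) and (2) is that a sum of $j$ independent steps can drift by about $j$ while spreading only by $\sqrt j$. The same effect causes the divergence of convolution powers with nonzero mean in the work of Bellow, Jones and Rosenblatt \cite{BJR}, and of averages along random walks with drift in \cite{LPRW}. Here we obtain such a drift inside one stationary weight, with a direction depending on $x$. For other bad weights, see Demeter and Jones \cite{DJ} on Besicovitch sequences, and the recent bounded Gowers uniform examples of Brokering Pinilla and Krause \cite{BPK}.

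The proof of (3) relies on Bourgain's multi-frequency inequality \cite{Bourgain}. Sorting frequencies by size and controlling the variation of their coefficients follows the strategy of \cite{DLTT}; see also Krause \cite{Krause}. The logarithmic bound comes from choosing the frequencies by a greedy energy argument. Each coefficient is then a martingale in $x$ with exponential tails, and a union bound over the frequencies costs only a logarithm.

We do not determine the exact critical exponent, and we prove no positive result for $q<2$.

\section{Proof of Theorem \ref{Main}}
For (1) and (2), we construct a sparse periodic set whose points, seen from a typical position, move once around the circle as the scale grows. We copy this set into both systems with Rokhlin towers. For (3), we prove a maximal inequality on $\ZZ$ with a logarithmic constant, and use it to approximate $f$ by bounded functions, to which Theorem \ref{RT} applies.

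\subsection{Proofs of (1) and (2) of Theorem \ref{Main}}

\begin{lemma}\label{periodic}
Let $K\ge64$ be a power of $4$, and put $Q=(K/2)^K$ and $P=2^KQ$. There are $P$-periodic sets $E,Z\subset\ZZ$, where $E$ has density $1/Q$ and $Z$ has density at most $K2^{-\sqrt K}$, with the following property. For every $x\notin Z$ there is $\theta\in\TT$ such that, for every $\beta\in\TT$, some integer $N\in[Q,P]$ satisfies
\[ \frac QN\,\#\Big\{1\le n\le N:\ x+n\in E,\ \|n\theta+\beta\|\le\frac5{\sqrt K}\Big\}\ge\frac38. \]
\end{lemma}

\begin{proof}
Put $b=K/2$. For $m\in\ZZ$, let $\epsilon_0(m),\dots,\epsilon_{K-1}(m)$ be the binary digits of $m$ modulo $2^K$, and set
\[ t(m)=\sum_{i=0}^{K-1}\epsilon_i(m)b^i\in[0,Q),\qquad E=\{mQ+t(m):m\in\ZZ\}. \]
Then $E$ has one point in each block $[mQ,(m+1)Q)$. Let $Z$ be the union of the blocks for which the digits of $m$ contain $\sqrt K$ consecutive ones. Both sets have the stated period and density.

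Let $x\notin Z$ lie in the block with index $m_0$. Define
\[ s_i=1-2\epsilon_i(m_0),\qquad\theta=\sum_{i=0}^{K-1}s_ib^{-i-1}. \]
Then $Q\theta\in\ZZ$ and $\|b^i\theta-s_i/b\|\le2/b^2$. The product $s_i(\epsilon_i(m)-\epsilon_i(m_0))$ is $1$ if the two digits differ and $0$ otherwise. Let $d(m)$ be the number of digits in which $m$ and $m_0$ differ. For $k=mQ+t(m)$ we obtain
\begin{equation}\label{hamming}
\Big\|\theta\,(k-t(m_0))-\frac{2d(m)}K\Big\|\le\frac{2K}{b^2}=\frac8K.
\end{equation}

Given $\beta$, put $\beta'=\beta+\theta(t(m_0)-x)$. Since $x\notin Z$, there is $0\le j<K$ with $\epsilon_j(m_0)=0$ and $\|j/K+\beta'\|\le(\sqrt K+1)/K$. Take $N=2^{j+1}Q$, and consider the $2^j$ integers
\[ m=2^j\lfloor m_0/2^j\rfloor+2^j+v,\qquad0\le v<2^j. \]
They satisfy $m_0<m<m_0+2^{j+1}$, so $n=mQ+t(m)-x$ lies in $[1,N]$, and $x+n\in E$. As $v$ varies, $d(m)-1$ has the binomial distribution with $j$ fair trials. By Chebyshev's inequality, $|d(m)-1-j/2|\le\sqrt K$ for at least $\frac34\,2^j$ values of $v$. For these values, \eqref{hamming} gives
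\[ \|n\theta+\beta\|\le\frac8K+\frac{2\sqrt K+2}K+\frac{\sqrt K+1}K\le\frac5{\sqrt K}.\qedhere \]
\end{proof}

\begin{lemma}\label{towers}
Let $64\le K_1<K_2<\cdots$ be powers of $4$, put $Q_k=(K_k/2)^{K_k}$, and let $c_k,d_k>0$ satisfy $c_kd_k\to\infty$. If $T$ is aperiodic, there are sets $E_k\subset X$ with $\mu(E_k)\le1/Q_k$ such that the following holds for $\mu$-a.e. $x$. Every aperiodic system $(Y,\mathcal G,\nu,S)$ contains sets $G_k$ with $\nu(G_k)\le10/\sqrt{K_k}$ for which
\[ f=\sup_k c_kQ_k\one_{E_k}\qquad\text{and}\qquad g=\sup_k d_k\one_{G_k} \]
satisfy \eqref{div}.
\end{lemma}

\begin{proof}
For each $k$, let $E,Z,P$ be given by Lemma \ref{periodic} with $K=K_k$. Take a Rokhlin tower for $T$ with levels $0,\dots,2^kP-1$ and measure at least $1-2^{-k}$. Let $E_k$ be the union of the levels with index in $E$. Call $x$ \emph{$k$-regular} if it lies in a level whose index is outside $Z$ and less than $2^kP-P$. The other points have measure at most $2^{1-k}+K_k2^{-\sqrt{K_k}}$. By the Borel-Cantelli lemma, almost every $x$ is $k$-regular for all large $k$. Fix such an $x$.

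If $x$ is not $k$-regular, put $G_k=\emptyset$. Otherwise, let $\theta$ be the frequency that Lemma \ref{periodic} assigns to the index of the level containing $x$. Take a Rokhlin tower for $S$ of height $2^kP$ and measure at least $1-2^{-k}$. Let $G_k$ be the union of its levels $i$ with $\|i\theta+\beta_0\|\le5/\sqrt{K_k}$. The average of $\nu(G_k)$ over $\beta_0\in\TT$ is at most $10/\sqrt{K_k}$, so we can choose $\beta_0$ to meet the required bound.

For almost every $y$ and all large $k$, the point $y$ lies in a level $i<2^kP-P$ of this tower. Lemma \ref{periodic} with $\beta=i\theta+\beta_0$ then gives an $N\ge Q_k$ with
\[ \frac1N\sum_{n=1}^Nf(T^nx)g(S^ny)\ge\frac38\,c_kd_k.\qedhere \]
\end{proof}

\begin{proof}[Proof of (1) of Theorem \ref{Main}]
Take $c_k=2^{-k}$ and $d_k=k2^k$, and choose $K_k$ so large that $\Psi(d_k)\le2^{-k}\sqrt{K_k}$. The functions in Lemma \ref{towers} satisfy $\int f\,d\mu\le\sum_kc_k<\infty$ and $\int\Psi(g)\,d\nu\le\sum_k\Psi(d_k)\nu(G_k)<\infty$.
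\end{proof}

\begin{proof}[Proof of (2) of Theorem \ref{Main}]
Take $K_k=4^{k+2}$, $c_k=k^3K_k^{-1/(2q)}$ and $d_k=k^{-2}K_k^{1/(2q)}$. Then $c_kd_k=k$ and $\int g^q\,d\nu\le10\sum_kk^{-2q}<\infty$. Since $\log Q_k\le K_k\log K_k$, for $\alpha<1/(2q)$ we have
\[ \int f\log^\alpha(2+f)\,d\mu\le\sum_kc_k\log^\alpha(2+c_kQ_k)\lesssim_q\sum_kc_k(K_k\log K_k)^\alpha<\infty.\qedhere \]
\end{proof}

\subsection{Proof of (3) of Theorem \ref{Main}}
For a sequence $w=(w_n)_{n\ge1}$, let $R_q(w)\in[0,\infty]$ be the norm on $\ell^q(\ZZ)$ of the operator
\[ g\mapsto\sup_{N\ge1}\frac1N\sum_{n=1}^N|w_n|\,|g(\cdot+n)|. \]
The quantity $R_q$ is homogeneous, countably subadditive, and monotone in $|w|$. By Calder\'on's transference principle \cite{Calderon}, in every system $(Y,\mathcal G,\nu,S)$ we have
\begin{equation}\label{transfer}
\Big\|\sup_N\frac1N\sum_{n=1}^N|w_n|\,|g\circ S^n|\Big\|_{L^q(\nu)}\le R_q(w)\norm{g}_{L^q(\nu)}.
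\end{equation}

We use three tools. The first is proved in \cite[Section 4]{Bourgain}; see also \cite{BKO}.

\begin{lemma}[Bourgain]\label{multifreq}
Let $\Lambda\subset\TT$ be finite and nonempty, and let $U_i=\{\theta:\dist(\theta,\Lambda)\le2^{-i}\}$. Then
\[ \Big\|\sup_{i\in\ZZ}|\one_{U_i}(D)g|\Big\|_2\lesssim\log^2(2|\Lambda|)\norm{g}_2. \]
\end{lemma}

\begin{lemma}[Rademacher-Menshov]\label{RM}
Let $u_0,\dots,u_B$ be measurable functions on $\TT$. Suppose that $|u_0|\le V$, and that $\sum_i|u_{a_i}-u_{a_{i-1}}|^2\le V^2$ pointwise for every increasing sequence of indices $(a_i)$. Then
\[ \Big\|\max_a|u_a(D)g|\Big\|_2\lesssim V\log(B+2)\norm{g}_2. \]
\end{lemma}

\begin{proof}
The binary expansion of $a$ writes $u_a-u_0$ as a sum of increments over dyadic blocks of indices, with at most one block of each length. For each length, bound the maximum over the blocks by their square function and apply Plancherel's theorem.
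\end{proof}

The third tool says that a dyadic martingale confined to a disc rarely has many jumps.

\begin{lemma}\label{martingale}
Let $I$ be an interval of $2^J$ integers, let $F:I\to\CC$, and let $r>0$. For $x\in I$ and $0\le j\le J$, let $X_j(x)$ be the average of $F$ over the dyadic subinterval of $I$ of length $2^j$ containing $x$. Put $\tilde X_j=X_j$ if $|X_i|\le r$ for all $j\le i\le J$, and $\tilde X_j=0$ otherwise. For integers $u\ge0$ and $t\ge1$, the proportion of $x\in I$ for which $(\tilde X_j(x))_j$ has more than $72\cdot4^ut$ jumps of size $r2^{-u}$ is at most $2^{-t}$.
\end{lemma}

\begin{proof}
We may assume that $|X_J|\le r$. Run the martingale from $j=J$ downwards. Stop it as soon as its modulus exceeds $r$ or its next increment has modulus greater than $2r$. This is a stopping time, because the increments on the two halves of an interval are opposite. The stopped martingale $X'$ is bounded by $3r$, and it agrees with $\tilde X$ until $X$ leaves the disc of radius $r$.

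Mark the successive times at which $X'$ differs by more than $r2^{-u-1}$ from its value at the previous marked time, starting from time $J$. The number of jumps of $\tilde X$ of size $r2^{-u}$ exceeds the number of marks by at most one. By orthogonality of martingale increments, the conditional expectation of the number of marks after any given mark is at most $9r^2/(r2^{-u-1})^2=36\cdot4^u$. Hence each further run of $72\cdot4^u$ marks has conditional probability at most $1/2$.
\end{proof}

The main estimate is the following.

\begin{prop}\label{key}
There is an absolute constant $C$ such that, for $2\le q<\infty$, $L\ge2$ and every finitely supported $w:\ZZ\to[0,L]$,
\[ \#\big\{x\in\ZZ:\ R_q(w(x+\cdot))>C(\log L)^{4/q}\big\}\le C\norm{w}_1. \]
\end{prop}

\begin{proof}
We may assume that $L$ is a power of $2$.

\emph{Step 1: Reduction to dyadic intervals.} Choose integers $a_j$ with $3a_j\equiv1\pmod{2^j}$. The intervals $[2^jm,2^j(m+1))$ form a nested dyadic grid on $\ZZ$, and so do their translates by $a_j$. At scale $2^j$, the left endpoints of the two grids are at least $(2^j-1)/3$ apart. Therefore $\{x,\dots,x+N\}$ lies in an interval of one of the grids of length at most $8N$.

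Fix one grid and a largest scale $2^J$. All bounds will be independent of $J$. Let $I_j(x)$ be the interval of length $2^j$ containing $x$, and for $0\le j\le J$ put
\[ m_j(\theta)=\expec_{k\in I_j(x)}\,w(k)e((k-x)\theta),\qquad\text{so that}\qquad m_j(D)g(y)=\expec_{k\in I_j(x)}\,w(k)g(y+k-x). \]
It suffices to prove that all but $O(\norm{w}_1)$ integers $x$ satisfy
\begin{gather}
\expec_{k\in I_j(x)}\,w(k)\le1\quad\text{for all }0\le j\le J,\label{mean}\\
\Big\|\max_j|m_j(D)g|\Big\|_2\lesssim(\log L)^2\norm{g}_2\quad\text{for all }g\in\ell^2(\ZZ).\label{goal}
\end{gather}
Indeed, \eqref{mean} bounds the same maximal operator by $1$ on $\ell^\infty$. Linearizing the maximum and interpolating gives the bound $O((\log L)^{4/q})$ on $\ell^q$, and we then let $J\to\infty$.

The dyadic maximal inequality shows that \eqref{mean} fails for at most $\norm{w}_1$ integers. When it holds,
\begin{equation}\label{lip}
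|m_j(\theta)|\le1,\qquad|m_j(\theta)-m_j(\lambda)|\le2\pi\,2^j\|\theta-\lambda\|.
\end{equation}

\emph{Step 2: Selection of frequencies.} For each \emph{level} $s\ge1$ we run the following procedure. Start with the function $W=0$ on $\ZZ$, and go through the dyadic intervals from length $2^J$ down to length $1$. At an interval $I$, suppose that some $\lambda\in\TT$ satisfies
\[ |\xi|>2^{-s-1},\qquad\text{where }\xi=\expec_{k\in I}\,(w-W)(k)e(k\lambda). \]
We then \emph{select} the pair $(I,\lambda)$ and add $2^{-s-1}(\xi/|\xi|)\,e(-k\lambda)\one_I(k)$ to $W$. We repeat this until no such $\lambda$ remains, and only then move on. Each selection lowers $\norm{w-W}_2^2$ by at least $4^{-s-1}|I|$. So the procedure ends, and, counting pairs with multiplicity,
\begin{equation}\label{packing}
\sum_{(I,\lambda)\text{ selected at level }s}|I|\le4^{s+1}\norm{w}_2^2\le4^{s+1}L\norm{w}_1.
\end{equation}

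\emph{Step 3: The exceptional set.} Put
\[ M_s=8^sL,\qquad h_s=\log M_s,\qquad r_s=2^{1-s}. \]
We discard $x$ in each of the following cases.
\begin{itemize}
\item The bound \eqref{mean} fails.
\item For some $s$, more than $M_s$ pairs $(I,\lambda)$ selected at level $s$ have $x\in I$.
\item For some $s\ge1$, some $u\ge0$ and some pair $(I,\lambda)$ selected at a level at most $s$, the point $x$ is in the exceptional subset of $I$ given by Lemma \ref{martingale} with $F(k)=w(k)e(k\lambda)$, $r=r_s$ and $t=h_s+u$.
\end{itemize}
By \eqref{packing}, the number of discarded points is at most a constant times
\[ \norm{w}_1+\sum_{s\ge1}\frac{4^sL\norm{w}_1}{M_s}+\sum_{s\ge1}\sum_{u\ge0}2^{-h_s-u}\,4^sL\norm{w}_1\lesssim\norm{w}_1. \]
Fix a remaining $x$. We prove \eqref{goal} for it.

\emph{Step 4: Decomposition by size.} Let $\Lambda_j^s$ be the set of $\lambda$ for which a pair $(I_i(x),\lambda)$ with $i\ge j$ was selected at a level at most $s$. Then $|\Lambda_j^s|\le2M_s$. Define
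\[ \Omega_j^s=\{\theta:\dist(\theta,\Lambda_j^s)\le M_s2^{-j}\}\quad(s\ge1),\qquad\Omega_j^0=\emptyset. \]
These sets grow when $s$ increases and when $j$ decreases. We claim that
\begin{equation}\label{small}
|m_j(\theta)|\le2^{-s}\qquad\text{for }\theta\notin\Omega_j^s.
\end{equation}
For $s=0$ this is \eqref{lip}. For $s\ge1$, consider $W$ at the moment when the level $s$ procedure leaves $I_j(x)$. On that interval, $W$ is a sum of at most $M_s$ exponentials $e(-k\lambda)$, with $\lambda\in\Lambda_j^s$ and coefficients of modulus $2^{-s-1}$. For each of them,
\[ |\expec_{k\in I_j(x)}\,e(k(\theta-\lambda))|\le\frac1{2^{j+1}\|\theta-\lambda\|}\le\frac1{2M_s}. \]
The function $w-W$ contributes at most $2^{-s-1}$ to $|m_j(\theta)|$, and \eqref{small} follows.

Put $m_j^s=m_j\one_{\Omega_j^s\setminus\Omega_j^{s-1}}$. By \eqref{small}, $m_j=\sum_{s\ge1}m_j^s$ and $|m_j^s|\le r_s$. Since $\sum_sr_sh_s^2\lesssim(\log L)^2$, it is enough to prove
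\begin{equation}\label{level}
\Big\|\max_j|m_j^s(D)g|\Big\|_2\lesssim r_sh_s^2\norm{g}_2.
\end{equation}
We fix $s$, and write $M,h,r$ for $M_s,h_s,r_s$.

\emph{Step 5: Freezing the frequency.} For $\lambda\in\Lambda_0^s$, let $j_\lambda$ be the largest $j$ with $\lambda\in\Lambda_j^s$. Put
\[ c_j(\lambda)=\begin{cases}m_j(\lambda)&\text{if $j\le j_\lambda$ and $|m_i(\lambda)|\le r$ for all $j\le i\le j_\lambda$},\\0&\text{otherwise.}\end{cases} \]
For $j\le j_\lambda$ this is, up to the constant factor $e(-x\lambda)$, the sequence $\tilde X_j(x)$ of Lemma \ref{martingale} for the pair $(I_{j_\lambda}(x),\lambda)$. By Step 3,
\begin{equation}\label{jumps}
(c_j(\lambda))_j\text{ has }O(4^u(h+u))\text{ jumps of size }r2^{-u},\quad\text{for every }u\ge0.
\end{equation}

For $\theta\in\Omega_0^s$, let $j(\theta)$ be the largest $j$ with $\theta\in\Omega_j^s$. Choose $\lambda(\theta)\in\Lambda_{j(\theta)}^s$ measurably, with $\|\theta-\lambda(\theta)\|\le M2^{-j(\theta)}$. Define $\gamma_j(\theta)=c_j(\lambda(\theta))$ on $\Omega_0^s$, and $\gamma_j=0$ elsewhere. We claim that
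\begin{equation}\label{square}
\sum_j|m_j(\theta)-\gamma_j(\theta)|^2\,\one_{\Omega_j^s\setminus\Omega_j^{s-1}}(\theta)\lesssim r^2h.
\end{equation}

Fix $\theta\in\Omega_0^s$ and write $\lambda=\lambda(\theta)$. Only indices $j\le j(\theta)\le j_\lambda$ with $\theta\notin\Omega_j^{s-1}$ contribute, and each contributes at most $4r^2$. Suppose that such an index satisfies $1\le j\le j(\theta)-4$ and $c_j(\lambda)\ne m_j(\lambda)$. Then $|m_i(\lambda)|>r$ for some $i\ge j$, so $s\ge2$ and $\lambda\in\Omega_i^{s-1}$ by \eqref{small}. It follows that
\[ \dist(\theta,\Lambda_{j-1}^{s-1})\le M_{s-1}2^{-i}+8M_{s-1}2^{-j(\theta)}\le M_{s-1}2^{1-j}. \]
Thus $\theta\in\Omega_{j-1}^{s-1}\setminus\Omega_j^{s-1}$, which is possible for at most one $j$. This index, the index $0$, and the indices $j>j(\theta)-2h$ together contribute $O(r^2h)$. For every other contributing index, $\gamma_j(\theta)=m_j(\lambda)$. By \eqref{lip}, their total is at most
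\[ \sum_{j\le j(\theta)-2h}\big(2\pi M2^{j-j(\theta)}\big)^2\lesssim M^{-2}\le r^2. \]
This proves \eqref{square}.

By \eqref{square} and Plancherel's theorem, we may replace $m_j^s$ in \eqref{level} by $\gamma_j(\one_{\Omega_j^s}-\one_{\Omega_j^{s-1}})$. So it remains to prove
\begin{equation}\label{last}
\Big\|\max_j|(\gamma_j\one_{\Omega_j})(D)g|\Big\|_2\lesssim rh^2\norm{g}_2,
\end{equation}
where $(\Lambda_j,\Omega_j)$ stands for $(\Lambda_j^\sigma,\Omega_j^\sigma)$ with $\sigma\in\{s-1,s\}$ and $\sigma\ge1$.

\emph{Step 6: The maximal estimate.} Going downwards from $J$, split $\{0,\dots,J\}$ greedily into intervals $\mathcal J=[j_-,j_+]$ on which $\Lambda_j$ is constant and
\[ |c_j(\lambda)-c_{j_+}(\lambda)|\le r/M\qquad\text{for all }j\in\mathcal J\text{ and }\lambda\in\Lambda_0^s. \]
The set $\Lambda_j$ changes at most $2M$ times. By \eqref{jumps} with $u=h$, each of the at most $2M$ frequencies forces $O(4^hh)$ new intervals. Hence the number $B$ of intervals satisfies $\log(B+2)\lesssim h$. For $j\in\mathcal J$ write
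\begin{equation}\label{three}
\gamma_j\one_{\Omega_j}=\gamma_{j_+}\one_{\Omega_{j_+}}+\one_{\Omega_j}\cdot\gamma_{j_+}\one_{\Omega_{j_-}\setminus\Omega_{j_+}}+(\gamma_j-\gamma_{j_+})\one_{\Omega_j}.
\end{equation}

The first term runs through $B$ multipliers, one for each $\mathcal J$. Take at most $B$ increments of $(c_j(\lambda))_j$ over non-overlapping ranges of $j$. Each has modulus at most $2r$. Sort them by size, and put $U=\lceil\log B\rceil$. By \eqref{jumps}, the sum of their squares is at most a constant times
\[ \sum_{u=0}^U4^u(h+u)\,r^24^{-u}+B\,r^24^{-U}\lesssim r^2h^2. \]
The indicator $\one_{\Omega_{j_+}}(\theta)$ changes its value at most once. So Lemma \ref{RM} applies with $V\lesssim rh$, and the first term contributes $O(rh^2\norm{g}_2)$ to \eqref{last}.

For the second term, let $g_{\mathcal J}=(\gamma_{j_+}\one_{\Omega_{j_-}\setminus\Omega_{j_+}})(D)g$. The sets $\Omega_{j_-}\setminus\Omega_{j_+}$ are pairwise disjoint, so $\sum_{\mathcal J}\norm{g_{\mathcal J}}_2^2\le r^2\norm{g}_2^2$. For $j\in\mathcal J$, the sets $\Omega_j$ are neighborhoods with dyadic radii of one set of at most $2M$ points. Lemma \ref{multifreq} gives
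\[ \Big\|\max_{\mathcal J}\max_{j\in\mathcal J}|\one_{\Omega_j}(D)g_{\mathcal J}|\Big\|_2^2\lesssim h^4\sum_{\mathcal J}\norm{g_{\mathcal J}}_2^2\le r^2h^4\norm{g}_2^2. \]

For the third term, let $g_\lambda$ be the part of $g$ with frequencies in $\{\theta:\lambda(\theta)=\lambda\}$. The contribution is pointwise at most
\[ \frac rM\sum_{\lambda\in\Lambda_0^s}\max_j|\one_{\Omega_j}(D)g_\lambda|. \]
Since $\Lambda_j$ takes at most $2M+1$ values, Lemma \ref{multifreq} bounds the norm of each maximum by $O(M^{1/2}h^2\norm{g_\lambda}_2)$. Also $\sum_\lambda\norm{g_\lambda}_2\le(2M)^{1/2}\norm{g}_2$. So this term too contributes $O(rh^2\norm{g}_2)$. This proves \eqref{last}, and the proposition follows.
\end{proof}

We now return to a system $(X,\mathcal F,\mu,T)$, and write $R_qf(x)=R_q\big((f(T^nx))_{n\ge1}\big)$.

\begin{lemma}\label{tail}
If $2\le q<\infty$, $\alpha>4/q$ and $f\in L(\log L)^\alpha$, then
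\[ \lim_{B\to\infty}R_q\big(f\one_{\{|f|>B\}}\big)(x)=0\qquad\text{for $\mu$-a.e. }x. \]
\end{lemma}

\begin{proof}
First let $0\le F\le L$ on $X$, with $L\ge2$. Restrict the supremum defining $R_q$ to $N\le N_0$. The resulting quantity depends continuously on the first $N_0$ weights, so it is measurable in $x$. Apply Proposition \ref{key} to $w(k)=F(T^kx)\one_{[1,H+N_0]}(k)$, count only the integers in $[1,H]$, integrate in $x$, and divide by $H$. Letting $H\to\infty$ and then $N_0\to\infty$, we obtain
\begin{equation}\label{weak}
\mu\big\{R_qF>C(\log L)^{4/q}\big\}\le C\norm{F}_{L^1(\mu)}.
\end{equation}

For $k\ge1$, let $f_k$ equal $|f|$ where $2^{k-1}<\log|f|\le2^k$, and $0$ elsewhere. Apply \eqref{weak} to $F=2^{k\alpha}f_k$, with $\log L=2^k+k\alpha$. For a suitable constant $C_\alpha$ this gives
\[ \sum_{k\ge1}\mu\big\{R_qf_k>C_\alpha2^{-k(\alpha-4/q)}\big\}\le C\sum_{k\ge1}2^{k\alpha}\norm{f_k}_{L^1(\mu)}<\infty. \]
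By the Borel-Cantelli lemma, $\sum_{k\ge k_0}R_qf_k(x)\to0$ as $k_0\to\infty$, for a.e. $x$. Subadditivity and monotonicity of $R_q$ complete the proof.
\end{proof}

\begin{proof}[Proof of (3) of Theorem \ref{Main}]
Remove from $X$ the null set of Lemma \ref{tail}, and the null sets of Theorem \ref{RT} for the bounded functions $f\one_{\{|f|\le B\}}$, $B=1,2,\dots$. Let $x$ be a remaining point, let $(Y,\mathcal G,\nu,S)$ be any system, and let $g\in L^q(\nu)$. Put
\[ \omega(y)=\limsup_{N,N'\to\infty}\Big|\frac1N\sum_{n=1}^Nf(T^nx)g(S^ny)-\frac1{N'}\sum_{n=1}^{N'}f(T^nx)g(S^ny)\Big|. \]
The averages for $f\one_{\{|f|\le B\}}$ converge for a.e. $y$. Hence \eqref{transfer} gives
\[ \norm{\omega}_{L^q(\nu)}\le2\,R_q\big(f\one_{\{|f|>B\}}\big)(x)\norm{g}_{L^q(\nu)} \]
for every $B$. The right side tends to $0$, so $\omega=0$ almost everywhere.
\end{proof}

\section{Corollaries}
In this section $(X,\mathcal F,\mu,T)$ is ergodic, and $a,b$ are distinct nonzero integers. The thresholds of Theorem \ref{Main} carry over to double recurrence weights.

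\begin{cor}\label{double}
Let $2\le q<\infty$ and $\alpha>4/q$. If $f_1\in L(\log L)^\alpha$ and $f_2\in L^\infty(\mu)$, then for $\mu$-a.e. $x$ the sequence $f_1(T^{an}x)f_2(T^{bn}x)$ is good for $L^q$. If $T$ is aperiodic, this statement is false for every $\alpha<1/(2q)$.
\end{cor}

\begin{proof}
Zorin-Kranich \cite{ZK} proved that, for bounded $f_1$ and $f_2$, the sequence is good for $L^\infty$ for a.e. $x$. Being bounded, it is then good for $L^q$ by the maximal ergodic theorem. For general $f_1$, truncating at height $B$ changes the sequence by at most $\norm{f_2}_\infty\big(|f_1|\one_{\{|f_1|>B\}}\big)(T^{an}x)$. Apply Lemma \ref{tail} to $T^a$ and argue as in the proof of (3). For the last assertion, take $f_2=1$ and apply (2) of Theorem \ref{Main} to $T^a$.
\end{proof}

This allows an unbounded $\phi$ in Theorem \ref{WW}, if the lower coefficients of the polynomial are generic.

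\begin{cor}
Let $q,\alpha,f_1,f_2$ be as in Corollary \ref{double}. For $\mu$-a.e. $x$ the following holds. For every $k\ge1$, $\theta\in\RR$ and $\phi\in L^q(\TT)$, the averages \eqref{wwavg} with
\[ p(n)=\theta n^k+\beta_{k-1}n^{k-1}+\dots+\beta_0 \]
converge for Lebesgue-a.e. $(\beta_0,\dots,\beta_{k-1})\in\TT^k$. If $T$ is aperiodic and $\alpha<1/(2q)$, this can fail already for $k=1$ and every irrational $\theta$.
\end{cor}

\begin{proof}
The substitution $p\mapsto p(\cdot+1)$ induces an invertible affine map $S$ of the coefficient torus $\TT^k$, which preserves Lebesgue measure. With $g(\beta)=\phi(\beta_0)$ we have $g(S^n\beta)=\phi(p(n))$, so Corollary \ref{double} applies. For $k=1$ and irrational $\theta$, the map $S$ is an aperiodic rotation. The failure then follows from (2) of Theorem \ref{Main}, applied to $T^a$, with $f_2=1$.
\end{proof}

Finally, for integrable stationary weights the Wiener-Wintner theorem does not imply the return times theorem.

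\begin{cor}
If $T$ is aperiodic, there is $f\in L^1(\mu)$ such that, for $\mu$-a.e. $x$, the weights $w_n=f(T^nx)$ have both of the following properties.
\begin{enumerate}
\item The averages $\frac1N\sum_{n=1}^Nw_ne(p(n))$ converge for every real polynomial $p$. The averages $\frac1N\sum_{n=1}^Nw_n\,g\circ S^{p(n)}$ converge in $L^2(\nu)$ for every system, every $g\in L^2(\nu)$ and every polynomial $p$ with integer coefficients.
\item Every aperiodic system carries a function $g\in\bigcap_{q<\infty}L^q(\nu)$ for which $\frac1N\sum_{n=1}^Nw_n\,g(S^ny)$ is unbounded for $\nu$-a.e. $y$.
\end{enumerate}
\end{cor}

\begin{proof}
Take $f$ from (1) of Theorem \ref{Main} with $\Psi(t)=e^t-1$, which gives the second property. By Birkhoff's theorem, for a.e. $x$,
\[ \lim_{B\to\infty}\limsup_{N\to\infty}\frac1N\sum_{n=1}^N\big(f\one_{\{f>B\}}\big)(T^nx)=0. \]
So Theorem \ref{WW}, with $f_1=f\one_{\{f\le B\}}$, $f_2=1$ and $(a,b)=(1,2)$, yields the convergence of the exponential averages. These are bounded uniformly in $N$ and $p$, and the spectral theorem gives the convergence in $L^2(\nu)$.
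\end{proof}

\end{document}
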